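\documentclass{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{mathtools,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\I}{\mathsf{I}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Id}{Id}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}

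\title{Crystallization of misfit dislocations in the regular honeycomb network}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Peierls--Nabarro model for a mismatched interface with hexagonal symmetry in three-dimensional linear elasticity is studied. For small misfit, the regular honeycomb of edge dislocations is shown to be the exact minimizer, and the only one up to translations. The smallness condition does not depend on the size of the system, and nothing is assumed on the shape, the topology or the separation of the competing dislocations. For film and substrate with equal elastic moduli the result covers Poisson ratios up to $2/7$. For small-angle twist boundaries it yields the hexagonal network of screw dislocations for every nonnegative Poisson ratio. The proof combines a sharp three-point inequality for lattice-valued functions with a representation of the elastic kernel by a truss under tension.
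\end{abstract}

\section{Introduction}
We determine the ground state of a three-dimensional model for misfit dislocations. The background is as follows. A film whose lattice parameter differs by a small relative amount $e_0$ from that of its substrate can shed its strain by placing dislocations at the interface. Abel, Ginster and Zwicknagl \cite{AGZ} found the scaling of the minimal energy in the planar model of \cite{FFLM}. Their construction uses equally spaced dislocations and costs an interfacial energy of order $e_0b\log(b/(e_0r_0))$, where $b$ is the length of the Burgers vector and $r_0$ the core radius. This supports the classical picture of a periodic array \cite{vdM}, but a scaling law cannot show that minimizers are periodic.

In three dimensions dislocations are curves, which may bend, split and join, and the question is which network they form. If the Burgers vectors form a triangular lattice, the expected answer is a honeycomb, see \cite{HL,KO}. We prove that this is the case. The physical origin of the functional and the earlier literature are described in Section \ref{sec:model}, after the statement of the theorem.

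\subsection{Main result}
Let $\tau_1=(\frac{\sqrt3}2,\frac12)$, $\tau_2=(-\frac{\sqrt3}2,\frac12)$ and $\tau_3=(0,-1)$, with indices taken modulo $3$. The vectors $b_i=\tau_{i+1}-\tau_{i+2}$ generate a triangular lattice $\Lambda$. Let $L\subseteq\Lambda$ be a sublattice of finite index and $\T=\R^2/L$. For $w:\T\to\R^2$ and $k\in L^*=\{k:k\cdot L\subseteq2\pi\Z\}$ we write $\hat w(k)=\fint we^{-ik\cdot x}$, where $\fint$ is the mean over $\T$. The components of $\hat w(k)$ along $k/|k|$ and $k^\perp/|k|$ are denoted by $\hat w_\parallel$ and $\hat w_\perp$. For $\eps,\alpha>0$ the energy per unit area is
\begin{equation}\label{eq:F}
\calF(w)=\sum_{k\in L^*\setminus\{0\}}|k|\big(|\hat w_\parallel|^2+\alpha|\hat w_\perp|^2\big)+\frac1\eps\fint\dist^2\big(x+w(x),\Lambda\big)\dd x,\qquad w\in H^{1/2}(\T;\R^2).
\end{equation}
The first term is the elastic energy of the two crystals and the second is their misfit energy. The parameter $\eps$ equals $\sqrt3e_0r_0/b$, and $\alpha$ is a ratio of elastic constants. Dislocations are the curves across which the point of $\Lambda$ closest to $x+w(x)$ changes.

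Let $u_0(x)$ be the point of $\Lambda$ closest to $x$. Its jump set is a regular honeycomb with edges of length $1$ parallel to the $\tau_i$. We set $v_0(x)=u_0(x)-x$ and define $w_0$ by $\hat w_0=\hat v_0/(1+\eps|k|)$.

\begin{Thm}[Honeycomb network]\label{thm:main}
There is $\eps_0>0$ such that the following holds for all $\eps\in(0,\eps_0]$, all $\alpha\ge5/7$ and all $L$. The minimizers of $\calF$ are exactly the functions
\[
w=w_0(\cdot-x_0)-x_0,\qquad x_0\in\R^2 .
\]
For such $w$ and almost every $x$, the point $u_0(x-x_0)$ is a point of $\Lambda$ closest to $x+w(x)$. The minimal energy is
\begin{equation}\label{eq:min}
E_\eps=\frac49\sum_{k\in\Lambda^*\setminus\{0\}}\frac1{|k|(1+\eps|k|)}\Big(\sum_{i=1}^3\cos\frac{k\cdot b_i}2\;\frac{\sin(k\cdot\tau_i/2)}{k\cdot\tau_i/2}\Big)^2=\frac{2\sqrt3}\pi\log\frac1\eps+O(1).
\end{equation}
\end{Thm}
\begin{proof}
Combine the upper bound, Proposition \ref{prop:ub}, with the lower bound, Proposition \ref{prop:lb}. The second assertion follows from $\calF(w_0)=E_\eps$ and Step 1 in the proof of Proposition \ref{prop:ub}.
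\end{proof}

The theorem is an exact statement at fixed $\eps$. Since $\eps_0$ does not depend on $L$, minimizers have the period of one hexagon however large the system is. The condition $L\subseteq\Lambda$ only says that the integrand in \eqref{eq:F} is $L$-periodic.

The result has limits. The constant $\eps_0$ is not explicit, and the film is flat and thick, so that the formation of islands studied in \cite{AGZ} plays no role. The bound $5/7$ comes from the method. We make no claim for smaller $\alpha$.

\subsection{The model}\label{sec:model}
The functional \eqref{eq:F} is the Peierls--Nabarro energy with the piecewise quadratic misfit potential of Koslowski, Cuiti\~no and Ortiz \cite{KCO}. Koslowski and Ortiz \cite{KO} used a model of this kind to compute hexagonal networks, and its line-tension limit was derived in \cite{CGM}.

\medskip\noindent{\bf Elastic energy.} Film and substrate are isotropic linearly elastic half-spaces. The normal displacement is continuous across the interface, and the tangential displacement jumps by $w$. Minimizing in the bulk leaves the energy
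\[
\tfrac12\sum_k|k|\big(\mu_\parallel|\hat w_\parallel|^2+\mu_\perp|\hat w_\perp|^2\big)
\]
per unit area. If both crystals have shear modulus $\mu$ and Poisson ratio $\nu$, then $\mu_\parallel=\frac\mu{2(1-\nu)}$ and $\mu_\perp=\frac\mu2$, see \cite{KCO}. For a rigid substrate, $\mu_\parallel=\frac{4\mu(1-\nu)}{3-4\nu}$ and $\mu_\perp=\mu$.

\medskip\noindent{\bf Misfit energy.} The two lattices are in registry where $e_0x+w(x)$ belongs to the Burgers lattice $\frac b{\sqrt3}\Lambda$. A deviation from registry costs $\frac{\mu_\parallel}{2r_0}$ times the squared distance to this lattice. There are no wells for stacking faults, so all dislocations are perfect. We measure lengths in units of $b/(\sqrt3e_0)$ and displacements in units of $b/\sqrt3$. Then the total energy per unit area is $\frac{\sqrt3}6\mu_\parallel e_0b\,\calF$, with $\alpha=\mu_\perp/\mu_\parallel$. By \eqref{eq:min}, its minimum is $\frac1\pi\mu_\parallel e_0b\,(\log\frac b{e_0r_0}+O(1))$.

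For equal moduli the condition $\alpha\ge5/7$ means $\nu\le2/7$, which includes the isotropic averages for Si, Ge and GaAs. For a rigid substrate it means $\nu\le1/8$.

\medskip\noindent{\bf Twist boundaries.} If the crystals differ by a small rotation about the normal, then $e_0x$ is replaced by $e_0x^\perp$, where $e_0$ is now the angle. Rotating the values of $w$ by $90^\circ$ exchanges the roles of $\mu_\parallel$ and $\mu_\perp$, and gives \eqref{eq:F} with $\alpha=1/(1-\nu)$. Theorem \ref{thm:main} therefore shows that a small-angle twist boundary is a regular honeycomb of screw dislocations whenever $\nu\ge-2/5$.

\medskip\noindent{\bf Related results.} Energy bounds for semi-coherent interfaces were proved in \cite{FPP,AGZ} and recently by Corica and Spadaro \cite{CS}. The closest earlier results on the arrangement of misfit dislocations concern one-dimensional interfaces, that is, they assume straight parallel lines. Fanzon, Ponsiglione and Scala \cite{FPS} proved asymptotic equidistribution, and De Luca, Ponsiglione and Spadaro \cite{DPS} proved periodicity; see also \cite{DGP}. For other nonlocal energies, minimality of lamellae \cite{Re} and of triangular lattices of droplets \cite{Mu} was obtained recently. The latter builds on recent results for point charges, cf.\ \cite{OA}. We do not use these results.

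\subsection{Competing networks}\label{sec:competitors}
The logarithmic term in \eqref{eq:min} does not determine the network. Let $(\delta_\lambda)_{\lambda\in\Lambda}$ be small and $L$-periodic, and let $u(x)$ minimize $|x-\lambda|^2+\delta_\lambda$ over $\lambda\in\Lambda$. The jump set of $u$ is an irregular honeycomb with the same edge directions and Burgers vectors as the regular one. It also has the same length, because $\Div u$ is $\sqrt3$ times its length measure and has mean $2$. This degeneracy of hexagonal networks was observed by Villain \cite{Vi}. It leaves one free parameter per cell, and the regular honeycomb is selected only by the terms of order one, which are of long range.

\subsection{Heuristics of the proof}
After $w$ is eliminated, the energy is a quadratic form in $v=u-x$, where $u$ takes values in $\Lambda$. The three functions $n_i=\frac23\tau_i\cdot u$ are integer-valued and have sum zero.

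An integer-valued variable with given mean has the least variance when it takes two consecutive values. This elementary fact underlies the Yamada condition \cite{Ya} and the hypermetric inequalities \cite{DL}. Applied to $n_i(x+z)-n_i(x)$, it is sharp for the honeycomb if $z$ lies outside a set $Z_i$ which covers one third of the plane. It is not sharp on $Z_i$. Each $n_i$ would prefer straight level lines, and the constraint $n_1+n_2+n_3=0$ forces them to zigzag. The proof deals with this frustration in three parts.
\begin{itemize}
\item Certain sums of the $n_i$ at \emph{three} points also take only two values for the honeycomb. This gives a sharp inequality for triangles with one side in each $Z_i$. We cover the long-range part of the kernel on the $Z_i$ exactly by such triangles.
\item We view the matrix-valued kernel as a stress field in the $z$-plane. Adding a divergence-free stress changes the energy only by a quadratic form in $\curl u$. We use this to remove the short-range part of the kernel from the $Z_i$ and to supply the short sides of the triangles.
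\item The resulting form in $\curl u$ has a good sign at high frequencies if $\alpha\ge5/7$. At bounded frequencies it is absorbed, because a dislocation with the wrong direction pays on each of the $\log(1/\eps)$ scales between the core and the cell.
\end{itemize}
We also set aside a nonnegative Fourier multiplier which vanishes on $\Lambda^*$, as in the linear programming bounds of \cite{CK}. The averaging over many scales in the last part is in the spirit of \cite{CGM}.

Throughout, $c$ and $C$ are positive constants which do not depend on $\eps$, $L$ or the configuration. Radial functions are also written as functions of $r=|z|$.

\section{Upper Bound}
We call $u:\R^2\to\Lambda$ a \emph{slip field} if $v(x)=u(x)-x$ belongs to $L^2(\T;\R^2)$. We set
\[
f(s)=\frac s{1+\eps s},\qquad \calE(v)=\sum_{k\ne0}\Big(f(|k|)|\hat v_\parallel|^2+f(\alpha|k|)|\hat v_\perp|^2\Big).
\]
Let $w_v$ be the function which has the same mean as $v$ and the Fourier components $\hat v_\parallel/(1+\eps|k|)$ and $\hat v_\perp/(1+\eps\alpha|k|)$.

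\begin{prop}\label{prop:ub}
Let $\eps\in(0,1]$ and $\alpha>0$.
\begin{itemize}
\item[(i)] Every slip field satisfies $\calF(w_v)\le\calE(v)$. For every $w$ there is a slip field with $\calF(w)\ge\calE(v)$, with equality only if $w=w_v$.
\item[(ii)] We have $\curl v_0=0$, $w_{v_0}=w_0$ and $\calE(v_0)=E_\eps$, and the expansion in \eqref{eq:min} holds.
\end{itemize}
\end{prop}
\begin{proof}
{\it Step 1: Elimination of $w$.} The misfit energy is the minimum of $\eps^{-1}\fint|w-v|^2$ over all slip fields. For fixed $v$, the sum of this term and the elastic energy is strictly convex in $w$. Minimizing each Fourier mode gives the minimizer $w_v$ and the value $\calE(v)$. This proves (i).

\medskip{\it Step 2: The kernel.} We have
\[
f(s)=\frac2\pi\int_0^\infty\frac{s^2}{s^2+\mu^2}\,\frac{\dd\mu}{1+\eps^2\mu^2}.
\]
The Bessel function $K_0(\mu r)=\int_\mu^\infty e^{-\lambda r}(\lambda^2-\mu^2)^{-1/2}\dd\lambda$ solves $(-\Delta+\mu^2)K_0(\mu|\cdot|)=2\pi\delta_0$. Moreover,
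\begin{equation}\label{eq:arcsine}
\frac2\pi\int_0^\lambda\frac{\dd\mu}{(1+t^2\mu^2)\sqrt{\lambda^2-\mu^2}}=\frac1{\sqrt{1+t^2\lambda^2}}.
\end{equation}
Hence $f(|k|)=\frac1{2\pi}\int_{\R^2}(1-\cos k\cdot z)K(z)\dd z$, where
\begin{equation}\label{eq:K}
K(r)=\frac2\pi\int_0^\infty\frac{\mu^2K_0(\mu r)}{1+\eps^2\mu^2}\dd\mu=\int_0^\infty e^{-\lambda r}h(\lambda)\dd\lambda,\qquad h(\lambda)=\frac{1-(1+\eps^2\lambda^2)^{-1/2}}{\eps^2}.
\end{equation}
Since $0\le\lambda^2/2-h\le C\eps^2\lambda^4$ and $c\min\{\lambda^2,\eps^{-2}\}\le h\le\eps^{-2}$, the kernel $K$ is decreasing and integrable on $\R^2$, and
\begin{equation}\label{eq:Kprop}
|K'|\le3r^{-4},\qquad |\partial_r^j(K-r^{-3})|\le C\eps^2r^{-5-j}\quad(j\le2),\qquad K\ge cr^{-3}\ \text{ for }r\ge\eps .
\end{equation}

{\it Step 3: Energy of the honeycomb.} The field $u_0$ is the gradient of $\max_{\lambda\in\Lambda}(\lambda\cdot x-|\lambda|^2/2)$, so $\curl v_0=0$. Its divergence is $\sqrt3\,\calH^1$ on the honeycomb. Modulo $\Lambda$ there are three edges, with midpoints $b_i/2$ and directions $\tau_i$, and a cell has area $3\sqrt3/2$. This gives the series in \eqref{eq:min}.

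Finally, $\calE(v_0)=\frac1{4\pi}\int KS\dd z$ with $S(z)=\fint|v_0(x+z)-v_0(x)|^2\dd x$. The function $S$ is bounded, and $S(z)=\frac23\sum_i|z\cdot b_i|+O(|z|^2)$. Thus $E_\eps=\frac{2\sqrt3}\pi\int_0^1Kr^2\dd r+O(1)$. We conclude with \eqref{eq:Kprop} for $r\ge\eps$ and with $K\le\eps^{-2}r^{-1}$ for $r\le\eps$.
\end{proof}

\section{Lower Bound}
\subsection{Preliminaries}
For a slip field we set $n_i=\frac23\tau_i\cdot u$. These functions are integer-valued, $\sum_in_i=0$ and $u=\sum_in_i\tau_i$. We define
\[
E_i=[0,1]\tau_i+\Lambda,\qquad Z_i=\{t\tau_{i+1}-t'\tau_{i+2}:0<t,t'<1\}+\Lambda=-Z_i .
\]
In the basis $(\tau_{i+1},\tau_{i+2})$, the lattice $\Lambda$ consists of the integer points with coordinate sum divisible by $3$. The set $Z_i$ is the union of the open unit squares whose lower left corner is an integer point with coordinate sum $\equiv2$ modulo $3$. Therefore
\begin{equation}\label{eq:complement}
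\R^2\setminus Z_i=\pm\big([0,1]\tau_{i+1}+[0,1]\tau_{i+2}\big)+\Lambda .
\end{equation}

A \emph{probe} is an expression of one of the forms
\begin{align*}
N(u)(x)&=n_i(x+z)-n_i(x),&&z\notin Z_i,\\
N(u)(x)&=\textstyle\sum_{i=1}^3n_{i+s}(x+s'p_i),&&p_i\in E_i,\quad s,s'\in\{-1,1\}.
\end{align*}
Since $\sum_i\tau_i=0$, in both cases $N(u)=\bar N+\ell_N(v)$. Here $\bar N$ is a constant independent of $u$, and $\ell_N$ is a linear operator on $L^2(\T;\R^2)$ whose values have mean zero. The next lemma is the source of all sharp inequalities below.

\begin{Lemma}\label{lem:probe}
For every probe there is $j\in\Z$ such that $N(u_0)\in\{j,j+1\}$ almost everywhere. For every slip field, the function $d_N=(N(u)-j)(N(u)-j-1)$ is nonnegative, and
\begin{equation}\label{eq:probe}
\fint\ell_N(v)^2-\fint\ell_N(v_0)^2=\fint d_N,\qquad|\ell_N(v)|\le1+\sqrt{d_N}.
\end{equation}
\end{Lemma}
\begin{proof}
Let first $u=u_0$. The derivative of $u_0$ on an edge is a positive multiple of some $b_l\otimes b_l$, and the three numbers $\tau_i\cdot b_l$ are $0$ and $\pm\frac32$. Hence $n_i$ is nonincreasing in the directions $\tau_{i+1}$ and $\tau_{i+2}$. Also $n_i(x+\lambda)=n_i(x)+\frac23\tau_i\cdot\lambda$ for $\lambda\in\Lambda$, so we may reduce $z$ and the $p_i$ modulo $\Lambda$.

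If $z\in[0,1]\tau_{i+1}+[0,1]\tau_{i+2}$, then
\[
0\ge N\ge n_i(x+2\tau_{i+1}+\tau_{i+2})-n_i(x)=-1 .
\]
For $-z$ the values are therefore $0$ and $1$. By \eqref{eq:complement} this settles the probes of the first form. If $p_i\in[0,1]\tau_i$ and $s'=1$, then
\[
0=\sum_in_{i+s}(x)\ge N\ge\sum_in_{i+s}(x+\tau_i)=\sum_in_{i+s}(x+\tau_1)+\frac23\sum_i\tau_{i+s}\cdot(\tau_i-\tau_1)=-1 .
\]
For $s'=-1$ the same argument gives $0\le N\le1$.

For general $u$ we have $d_N\ge0$ because $N(u)$ is an integer. Moreover $\fint d_N=\fint\ell_N(v)^2+(\bar N-j)(\bar N-j-1)$, and this vanishes for $u_0$. The last claim follows from $\bar N\in[j,j+1]$.
\end{proof}

A \emph{truss} is a triple $m=(m_1,m_2,m_3)$ of finite even signed measures on $\R^2$. We identify it with the matrix-valued measure $\sum_i\tau_i\otimes\tau_i\,m_i$. With $S_i(z)=\fint|\tau_i\cdot(v(x+z)-v(x))|^2\dd x$ it defines the quadratic form
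\[
Q_m(v)=\frac1{4\sqrt3\pi}\sum_i\int S_i\dd m_i=\sum_k\overline{\hat v(k)}\cdot M_m(k)\hat v(k),\qquad M_m(k)=\frac1{2\sqrt3\pi}\int(1-\cos k\cdot z)\dd m .
\]
Densities are always taken with respect to $\frac2{\sqrt3}\calL^2$, which is the Lebesgue measure in the coordinates given by any two of the $\tau_i$. We write $\I=\sqrt3\Id\calL^2$ for the matrix-valued measure whose three components have density $1$. Thus $M_{K\I}=f(|k|)\Id$.

\begin{Def}
A truss is \emph{free} if $|m_i|(Z_i)=0$ for all $i$. It is \emph{triangular} if there is a finite positive measure on $E_1\times E_2\times E_3$ such that each $m_i$ is the even part of its image under $(p_1,p_2,p_3)\mapsto p_{i+1}-p_{i+2}$. It is \emph{calibrated} if it is the sum of a nonnegative free truss and a triangular truss.
\end{Def}

\begin{Lemma}\label{lem:cal}
Let $m$ be calibrated. There is a positive measure $\sigma$ on the set of probes, of mass at most $C\sum_im_i(\R^2)$, such that $Q_m(v)=\int\fint\ell_N(v)^2\dd\sigma(N)$ for all $v\in L^2(\T;\R^2)$. In particular, every slip field satisfies
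\[
Q_m(v)-Q_m(v_0)=\int\fint d_N\dd\sigma(N)\ge0 .
\]
\end{Lemma}
\begin{proof}
For $z\notin Z_i$ we have $S_i(z)=\frac94\fint\ell_N(v)^2$ with the corresponding probe. For the triangular part we use the identity
\[
\sum_{s=\pm1}\Big(\sum_i\tau_{i+s}\cdot V_i\Big)^2=\sum_i\big(\tau_i\cdot(V_{i+1}-V_{i+2})\big)^2+\sqrt3\sum_i\det(V_i,V_{i+1}),\qquad V_i\in\R^2,
\]
which follows by expanding the squares. We insert $V_i=v(x+s'p_i)$ and take the mean. The mean of $\det(V_i,V_{i+1})$ is odd in $s'$, as one sees by translating $x$ by $p_i+p_{i+1}$. Summing over $s'=\pm1$ gives
\[
\sum_iS_i(p_{i+1}-p_{i+2})=\frac98\sum_{s,s'}\fint\ell_N(v)^2 .\qedhere
\]
\end{proof}

A \emph{self-stress} is a compactly supported truss with $\Div m=0$. Its Fourier transform is symmetric and satisfies $\hat m(k)k=0$ and $\hat m(0)=0$. With $P_\perp$ the projection onto $\R k^\perp$, this gives
\begin{equation}\label{eq:selfstress}
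M_m=-g_mP_\perp,\qquad g_m=\frac{\tr\hat m}{2\sqrt3\pi}.
\end{equation}
We build self-stresses from \emph{bars}. A bar is a segment parallel to some $\tau_i$, and it contributes its tension times $\calH^1$ to $m_i$. The divergence of a bar with tension $1$ consists of two unit forces at its endpoints, directed into the bar. Its Fourier transform is bounded by $2/k_{\min}$, where $k_{\min}=\min_i|k\cdot\tau_i|$.

From now on $(a_1,a_2)$ denotes any of the twelve ordered pairs of vectors $\pm\tau_i$ which enclose an angle of $60^\circ$. In the sector that they span we write $z=t_1a_1+t_2a_2$, so that $|z|^2=t_1^2+t_1t_2+t_2^2$. We note that
\begin{equation}\label{eq:freebars}
\text{bars in }[0,1]a_1+[0,1]a_2\text{ which are parallel to }a_1\text{ or }a_2\text{ are free.}
\end{equation}
By symmetry it suffices to check this for the direction $a_1$ and $(a_1,a_2)=(\tau_1,-\tau_2)$. Then $z=-(t_1+t_2)\tau_2-t_1\tau_3$ lies in $[-2,0]\tau_2+[-1,0]\tau_3$, which does not meet $Z_1$.

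We first treat the short-range part of $K$, one disc at a time. For $0\le t\le R$ let
\[
\gamma_R(t)=\sqrt{R^2-3t^2/4}-t/2,\qquad Y_R(t)=2(R-t)-\gamma_R(t).
\]
The point $\gamma_R(t)a_1+ta_2$ runs through an arc of $\partial B_R$. The truss $y_R$ consists of the bars $[ta_2,\gamma_R(t)a_1+ta_2]$ with tension $(2+\gamma_R'(t))\dd t$, for all twelve pairs, and of the six radii in the directions $\pm\tau_i$, with tension $Y_R(t)$ at distance $t$ from the origin.

\begin{Lemma}\label{lem:disc}
The truss $y_R$ is nonnegative, and it is free if $R\le1$. We have $Y_R(t)\ge R-3t/2$. At $z=t_1a_1+t_2a_2$, the component of $y_R$ in direction $a_1$ has density at least $1$ if $R>\max\{|z|,\sqrt3t_2\}$. Moreover, $y_R-\one_{B_R}\I$ is a self-stress, and the function $g_R$ associated to it by \eqref{eq:selfstress} satisfies
\begin{equation}\label{eq:gR}
|g_R(k)|\le C\min\{R^4|k|^2,\ R^2,\ R/k_{\min}\}.
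\end{equation}
\end{Lemma}
\begin{proof}
We drop the index of $\gamma_R$. We have $\gamma'=-\frac{2t+\gamma}{t+2\gamma}\in[-2,-\frac12]$, and $\gamma'\ge-1$ if $\sqrt3t\le R$. Also $Y_R(t)=\int_t^R(2+\gamma')$ and $\gamma\le R-t/2$. With \eqref{eq:freebars} this gives the first three statements.

The bars ending on an element of the arc exert the force $-[(2+\gamma')a_1-(1+2\gamma')a_2]\dd t$. This is $\sqrt3$ times the inner normal times the length element, and so it equals $\Div(\one_{B_R}\I)$. Let $a_1'=a_2-a_1$ be the second neighbour of $a_2$. The two bars ending at $ta_2$ exert the force $(2+\gamma')(a_1+a_1')\dd t=-Y_R'(t)a_2\dd t$, which is balanced by the radius. The six radii balance each other at the origin.

Finally, both trusses have mass at most $CR^2$ and are superpositions of bars of constant tension, with total tension at most $CR$. This gives \eqref{eq:gR}.
\end{proof}

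The restriction $\alpha\ge5/7$ comes from the next estimate, in which $\sqrt3/6>2/7$.

\begin{Lemma}\label{lem:gain}
The function $g_\infty=\int_0^\infty g_R\,|K'(R)|\dd R$ satisfies
\begin{equation}\label{eq:gain1}
g_\infty(k)\ge\frac{\sqrt3}6\,\frac{|k|}{(1+\eps|k|)(1+\frac57\eps|k|)}.
\end{equation}
If $|k|\ge1/\eps$, then also $g_\infty(k)\ge c\,\eps^{-1}(1+\eps k_{\min})^{-1}$.
\end{Lemma}
\begin{proof}
Let $k_i=k\cdot\tau_i$ and $\Pi=k_1k_2k_3$. By continuity we may assume $\Pi\ne0$.

\medskip{\it Step 1: Airy function.} Every self-stress has the form $-\cof D^2\Psi$ with a compactly supported function $\Psi$. Its third component is then $\frac43\partial_{\tau_1}\partial_{\tau_2}\Psi$, and the trace of its Fourier transform is $|k|^2\hat\Psi$. For $y_R-\one_{B_R}\I$ we obtain $\partial_{t_1}\partial_{t_2}\Psi=\frac{\sqrt3}2\one_{B_R}$ in each open sector, that is, $\Psi=\frac{\sqrt3}2\int_{t_1}^\infty\int_{t_2}^\infty\one_{B_R}$. We compute $\hat\Psi$ by Fubini's theorem, combine opposite sectors, and then integrate in $R$. The result is
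\[
g_\infty=\frac{\sqrt3|k|^2}{4\pi}\sum_i\iint K\,\frac{1-\cos t_1k_{i+1}-\cos t_2k_{i+2}+\cos(t_1k_{i+1}-t_2k_{i+2})}{k_{i+1}k_{i+2}}\dd t_1\dd t_2,
\]
where $K=K(t_1a_1+t_2a_2)$ and $t_1,t_2>0$. Since $\sum_ik_i=0$,
\begin{equation}\label{eq:JH}
g_\infty=\frac{\sqrt3|k|^2}{4\pi\Pi}\sum_ik_i(J_i+H_i),\qquad J_i=\iint K\cos(t_1k_{i+1}-t_2k_{i+2}),\quad H_i=\iint K\cos t_1k_i .
\end{equation}

{\it Step 2: Evaluation.} The $k_i$ are the roots of $X^3-\frac34|k|^2X-\Pi$. The real part of the logarithmic derivative of this polynomial on the imaginary axis gives
\begin{equation}\label{eq:U}
\sum_i\frac{k_i}{\lambda^2+k_i^2}=-\Pi\,U(\lambda),\qquad U(\lambda)=\frac{3\lambda^2+\frac34|k|^2}{\prod_i(\lambda^2+k_i^2)}=\frac{3\lambda^2+\frac34|k|^2}{\lambda^2(\lambda^2+\frac34|k|^2)^2+\Pi^2}.
\end{equation}
We abbreviate $A=\sqrt{1+\eps^2\lambda^2}$ and $s=\sqrt{|k|^2+\lambda^2}$. With $\rho=\sqrt{1+y+y^2}$, formula \eqref{eq:K} and an integration by parts in $\lambda$ yield
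\[
\int_0^\infty K\dd t_2=t_1\int_0^\infty K(t_1\rho)\dd y=\int_0^\infty e^{-\lambda t_1}\int_0^\infty\frac{h'(\lambda/\rho)}{\rho^2}\dd y\dd\lambda=\int_0^\infty e^{-\lambda t_1}\frac{2\lambda}{A(2A+1)}\dd\lambda,
\]
because $h'(\lambda/\rho)\rho^{-2}=\lambda(\rho^2+\eps^2\lambda^2)^{-3/2}$. Hence
\[
\frac1\Pi\sum_ik_iH_i=-\int_0^\infty\frac{2\lambda^2}{A(2A+1)}\,U\dd\lambda .
\]
To compute $J_i$ we first replace $K$ by $K_0(\mu r)$. Green's formula in the sector gives
\[
(\mu^2+|k|^2)J_3=\frac{2\pi}{3\sqrt3}+\frac23\big[(k_2-k_3)I_1+(k_1-k_3)I_2\big],
\]
and cyclically, where
\[
I_i=\int_0^\infty K_0(\mu t)\sin(k_it)\dd t=\int_\mu^\infty\frac{k_i}{\lambda^2+k_i^2}\frac{\dd\lambda}{\sqrt{\lambda^2-\mu^2}} .
\]
Using $(k_2-k_3)^2=3(|k|^2-k_1^2)$, $\sum_ik_i=0$ and \eqref{eq:U}, we find
\[
\frac1\Pi\sum_ik_iJ_i=-\frac2\Pi\sum_i\frac{|k|^2-k_i^2}{\mu^2+|k|^2}I_i=\frac2{\mu^2+|k|^2}\int_\mu^\infty\frac{s^2U\dd\lambda}{\sqrt{\lambda^2-\mu^2}} .
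\]
We integrate in $\mu$ as in \eqref{eq:K}. By partial fractions and \eqref{eq:arcsine}, the weight of $U(\lambda)$ becomes
\[
\frac{2s^2}{1-\eps^2|k|^2}\Big(\frac1A-\frac{|k|}s\Big)=\frac{2\lambda^2s}{A(s+|k|A)} .
\]
Inserting both contributions in \eqref{eq:JH}, we arrive at
\begin{equation}\label{eq:gformula}
g_\infty=\frac{\sqrt3|k|^2}{2\pi}\int_0^\infty\frac{\lambda^2(2s-|k|)}{(s+|k|A)(2A+1)}\,U(\lambda)\dd\lambda .
\end{equation}

{\it Step 3: Estimates.} Since $\Pi^2\le|k|^6/16$, we have $U\ge3(\lambda^2+|k|^2)^{-1}(\lambda^2+|k|^2/4)^{-1}$. Put $\lambda=|k|x$, $S=\sqrt{1+x^2}$ and $\kappa=\frac{10}{13}\eps|k|$. From $A\le1+\eps^2\lambda^2/2$ we get
\[
(S+A)(2A+1)\le3(S+1)+\eps^2\lambda^2(S+\tfrac52)\le3(S+1)(1+\tfrac7{12}\eps^2\lambda^2)\le3(S+1)(1+\kappa^2x^2).
\]
From $(S+1)^2\le\frac43(x^2+4)$ we get
\[
\frac{2S-1}{S+1}=\frac12+\frac{3x^2}{2(S+1)^2}\ge\frac{13}8-\frac9{2(x^2+4)}.
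\]
For positive $c_j$, the integral $\int_0^\infty x^2\prod_{j\le n}(x^2+c_j^2)^{-1}\dd x$ equals $\frac\pi2\prod_{i<j}(c_i+c_j)^{-1}$ if $n=3$, and $\sum_jc_j$ times this expression if $n=4$. Therefore
\[
\frac{g_\infty}{|k|}\ge\frac{\sqrt3}{2\pi}\int_0^\infty\frac{x^2\big(\frac{13}8-\frac9{2(x^2+4)}\big)\dd x}{(x^2+1)(x^2+\frac14)(1+\kappa^2x^2)}=\frac{\sqrt3}6\,\frac{41+46\kappa}{40+140\kappa+140\kappa^2+40\kappa^3}.
\]
Now $(1+\eps|k|)(1+\frac57\eps|k|)\ge1+2.2\kappa+1.2\kappa^2$. The product of this polynomial with $41+46\kappa$ exceeds the last denominator by $1-3.8\kappa+10.4\kappa^2+15.2\kappa^3>0$. This proves \eqref{eq:gain1}.

For $\lambda\le|k|$ the integrand in \eqref{eq:gformula} is at least $c\lambda^2A^{-2}|k|^{-2}(\lambda^2+k_{\min}^2)^{-1}$. If $|k|\ge1/\eps$, we integrate this over $(\lambda_0/2,\lambda_0)$ with $\lambda_0=\max\{1/\eps,k_{\min}\}\le|k|$ and obtain the second claim.
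\end{proof}

We turn to the long-range part. Fix a radial cut-off $\chi\in C_c^\infty(B_2;[0,1])$ with $\chi=1$ on $B_1$. For a large parameter $T$ let
\[
W(k)=\tfrac12|k|e^{-T|k|}\chi(k),\qquad G(z)=\min\{K(z),K(1)\}+\frac1{2\pi}\int_{\R^2}W(k)e^{ik\cdot z}\dd k .
\]
The nonzero vectors of $\Lambda^*$ have length at least $4\pi/3$, so $W$ vanishes on $\Lambda^*$. Without the cut-off, the last term of $G$ would be $\frac12(2T^2-r^2)(T^2+r^2)^{-5/2}\ge-\frac12r^{-3}$. The error due to the cut-off tends to zero in the Schwartz class as $T\to\infty$. With \eqref{eq:Kprop} it follows that $G$ and $G'$ converge uniformly to $G_*=\min\{1,r^{-3}\}$ and $G_*'$ as $T\to\infty$ and $\eps\to0$. It also follows that, for large $T$ and small $\eps$,
\begin{equation}\label{eq:Gprop}
G\ge\tfrac13G_*,\qquad|G'|\le C(1+r)^{-4},\qquad|G''|\le Cr^{-5}\ \text{ for }r>1,
\end{equation}
with $C$ independent of $T$.

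The points of $E_3$ are $p=(\pm\frac{\sqrt3}2j,P)$ with an integer $j\ge0$, where $P\in[-1,0]+3\Z$ if $j$ is even and $P\in[\frac12,\frac32]+3\Z$ if $j$ is odd. For $t\in[0,1]$ and $l\ge0$ we put
\[
y=P-\tfrac t2,\qquad x_{2l}=\tfrac{\sqrt3}2(j+2l+t),\qquad x_{2l+1}=\tfrac{\sqrt3}2(j+2l+2-t),
\]
so that $x_0\le x_1\le\dots$, and we define
\[
F_p(t)=\sum_{n\ge0}(-1)^nG(x_n,y),\qquad \bar F(t)=\frac12\int_{E_3}F_p(t)\dd\calH^1(p).
\]
Note that $F_p(1)=0$. Up to null sets, $(t,p)\mapsto z=t\tau_1-p$ is a bijection from $(0,1)\times E_3$ to $Z_2$, and it maps $\dd t\dd\calH^1(p)$ to $\frac2{\sqrt3}\calL^2$. Writing $F(z)=F_p(t)$, we have
\begin{equation}\label{eq:telescope}
F(z)+F(-z)=G(z)\qquad\text{on }Z_2 .
\end{equation}
Indeed, if the first coordinate of $z$ is positive, then $z=(x_0,-y)$, and the sequence belonging to $-z$ is $x_1,x_2,\dots$, with the same value of $|y|$.

\begin{Lemma}\label{lem:far}
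If $T$ is large and $\eps$ is small, then every $F_p$ is decreasing, and $\bar F(t)\le4(1-t)$.
\end{Lemma}
\begin{proof}
{\it Step 1: Reduction of the first claim to $G_*$.} With $r_n=|(x_n,y)|$ we have
\[
-2F_p'=-\sqrt3\sum_n\partial_1G(x_n,y)+\sum_n(-1)^n\partial_2G(x_n,y).
\]
The $x_n$ form two progressions of step $\sqrt3$. Comparing the sums with integrals and using \eqref{eq:Gprop}, we get $-F_p'\ge G(r_0)-Cr_0^{-4}$ for $r_0>1$. This is positive if $r_0$ exceeds a constant independent of $T$ and $\eps$. Moreover, as $T\to\infty$ and $\eps\to0$, the function $F_p'$ converges uniformly to its counterpart for $G_*$. It therefore suffices to show that, for $G=G_*$, the function $-F'_p$ has a positive lower bound on each bounded range of $r_0$.

\medskip{\it Step 2: Monotonicity for $G_*$.} With $\xi_n=\sqrt3x_n$ we have
\[
-\tfrac23F_p'=\sum_n\big(\xi_n-(-1)^ny\big)r_n^{-5}\one_{\{r_n>1\}} .
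\]
If $|y|<\frac32$, then all terms are nonnegative, since $\xi_n\ge\frac32$ unless $n=j=0$, in which case $y\le0$. The term $n=3$ gives the required bound. If $y\le-\frac32$, then the alternating part of the sum is nonnegative, and we conclude in the same way.

Let $y\ge\frac32$. The terms $n=2l-1$ and $n=2l$ add up to
\[
\tfrac32(2l+j)\big(r_{2l-1}^{-5}+r_{2l}^{-5}\big)+\big(y-\tfrac32t\big)\big(r_{2l-1}^{-5}-r_{2l}^{-5}\big).
\]
The second summand is nonnegative, and the mean of $r_{2l-1}^2$ and $r_{2l}^2$ is at most $r_0^2+3l(l+j)$. By convexity,
\begin{equation}\label{eq:B}
-\tfrac23r_0^5F_p'\ge\xi_0-y+B_j(r_0),\qquad B_j(r)=3\sum_{l\ge1}(2l+j)\Big(1+\frac{3l(l+j)}{r^2}\Big)^{-5/2}.
\end{equation}
The trapezoidal rule with nodes $l(l+j)$, $l\ge0$, overestimates the integral of a convex function. This gives $B_j(r)\ge\frac23r^2-\frac32(j+1)$. Hence the right-hand side of \eqref{eq:B} is at least $\frac23r_0^2-r_0-\frac32\ge\frac16$ if $r_0\ge\frac52$.

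There remains the case $r_0<\frac52$ and $y>\xi_0$. By the description of $E_3$, this forces $j=0$ and $P\ge2$. The first term of $B_0(2)$ exceeds $1.48$, and the next four terms are at least $0.375$, $0.107$, $0.039$ and $0.017$. So $B_0(2)\ge2.01$. On $[\frac32,\frac52]$, the logarithmic derivative $r\partial_r\log$ of the $l$-th term is $15l^2/(r^2+3l^2)$. It lies in $[1,5]$, and it is at most $3$ for $l=1$. If $r_0\ge2$, it follows that $B_0(r_0)\ge r_0+0.01\ge y+0.01$. If $r_0<2$, Bernoulli's inequality gives
\[
B_0(r_0)\ge1.48(r_0/2)^3+0.53(r_0/2)^5\ge0.01+4r_0-6,
\]
whereas $y-\xi_0=y-3(P-y)\le4r_0-6$. This proves the first claim.

\medskip{\it Step 3: Estimate for $\bar F$.} Let $\bar t=1-t$. Collecting the contributions of the columns of $E_3$, we find
\begin{equation}\label{eq:Fbar}
\bar F(t)=\frac12\sum_{n\ge1}n\int_{\frac{\sqrt3}2(n-\bar t)}^{\frac{\sqrt3}2(n+\bar t)}\int_{\Omega_n}-\partial_1G(x,y)\dd y\dd x,
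\end{equation}
where $\Omega_n=\frac t2+[0,1]+3\Z$ for odd $n$ and $\Omega_n=\Omega_1+\frac32$ for even $n$. By \eqref{eq:Gprop} and dominated convergence, $\bar F/\bar t$ converges uniformly to its counterpart for $G_*$. So it suffices to prove $\bar F\le\frac{15}4\bar t$ for $G=G_*$.

The sets $\Omega_1$ and $-\Omega_1$ have disjoint interiors, so in the term $n=1$ we may replace $\Omega_1$ by $(0,\infty)$. The integral $\int_0^\infty-\partial_1G_*\dd y$ equals $2x^{-3}$ for $x\ge1$. For $x\le1$ it equals $\int_1^\infty3xr^{-4}(r^2-x^2)^{-1/2}\dd r$, which increases with $x$. Hence it is at most $2$. Since also $\int_0^\infty G_*(0,y)\dd y=\frac32$, the term $n=1$ is at most $\min\{\sqrt3\,\bar t,\frac34\}$.

For $n\ge2$ we use $|\Omega_n\cap[-s,s]|\le\frac23(s+1)$. By the layer cake formula, $\int_{\Omega_n}3xr^{-5}\dd y\le\frac43x^{-3}+2x^{-4}$. These terms of \eqref{eq:Fbar} therefore contribute at most
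\[
D(\bar t)=\frac12\sum_{n\ge2}n\big(\varphi(n-\bar t)-\varphi(n+\bar t)\big),\qquad\varphi(s)=\frac8{9s^2}+\frac{16}{9\sqrt3s^3}.
\]
The function $D$ is convex, $D(0)=0$, and summation by parts gives
\[
D(\tfrac12)\le\varphi(\tfrac32)+\tfrac12\int_2^\infty\varphi<1,\qquad D(1)=\tfrac12\varphi(2)+\sum_{n\ge1}\varphi(n)<3 .
\]
Thus $\bar F\le(2+\sqrt3)\bar t$ for $\bar t\le\frac12$ and $\bar F\le4\bar t-\frac14$ for $\bar t\ge\frac12$. Both bounds are at most $\frac{15}4\bar t$.
\end{proof}

We can now assemble the comparison form.

\begin{prop}\label{prop:truss}
If $T$ is large and $\eps$ is small, there is a self-stress $\mathfrak s$ supported in $B_2$, with mass at most $C$ and $|g_{\mathfrak s}|\le C/(1+k_{\min})$, such that
\[
m^\eta=G\I+\mathfrak s+\int_\eta^1y_R\,|K'(R)|\dd R
\]
is calibrated for every $\eta\in[0,\frac14]$. Outside $B_2\cup Z_i$, the $i$-th component of its free part has density $G$.
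\end{prop}
\begin{proof}
By Lemma \ref{lem:disc} it suffices to treat $\eta=\frac14$.

\medskip{\it Step 1: Triangles.} Let $\varrho=2(1-2s)_+\dd s+\frac12\delta_1$, a probability measure on $[0,1]$. For $s,\theta\in(0,1]$ put $\bar s=\min\{s,\theta\}$. We define a measure-preserving map $t\mapsto t'$ of $(0,\theta)$ by
\[
t'=\bar s-t\quad\text{for }t<\bar s,\qquad t'=\bar s+\theta-t\quad\text{for }t>\bar s .
\]
We give the triples $(t\tau_1,t'\tau_2,p)\in E_1\times E_2\times E_3$ the weight
\[
-F_p'(\theta)\,\one_{\{t<\theta\}}\dd t\dd\theta\dd\varrho(s)\dd\calH^1(p),
\]
which is nonnegative and has finite mass by Lemma \ref{lem:far}. Both $(t,p)$ and $(t',p)$ are then distributed with density $F_p$. By \eqref{eq:telescope} and its mirror image, the associated triangular truss has density $G/2$ on $Z_2$ in its second component and on $Z_1$ in its first.

We add the two rotated copies of this truss. The result is triangular. It consists of the density $G$ on $Z_i$ in the $i$-th component, for each $i$, and of the bars
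\begin{equation}\label{eq:crossbars}
[\bar sa_1,\bar sa_2]\quad\text{and}\quad[\theta a_1+\bar sa_2,\ \bar sa_1+\theta a_2]
\end{equation}
with tension $1$ in each of the six sectors, integrated with respect to $-\bar F'(\theta)\dd\theta\dd\varrho(s)$.

\medskip{\it Step 2: The self-stress.} For fixed $s$ and $\theta$ we add the following bars to \eqref{eq:crossbars}:
\begin{itemize}
\item for each of the twelve pairs, $[\theta a_2,\theta a_2+\bar sa_1]$ with tension $1$ and $[\bar sa_2,\bar sa_2+\theta a_1]$ with tension $-1$; these cancel if $s\ge\theta$;
\item for each of the six directions $a$, $[0,\bar sa]$ with tension $-1$ and $[\bar sa,\theta a]$ with tension $1$.
\end{itemize}
All of them are free by \eqref{eq:freebars}. With $a_1'=a_2-a_1$, the forces at $\theta a_1+\bar sa_2$, at $\theta a_2$ and at $\bar sa_2$ are
\[
(a_2-a_1)-a_2+a_1,\qquad a_1+a_1'-a_2,\qquad(a_1-a_2)+(a_1'-a_2)-a_1-a_1'+2a_2 .
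\]
They vanish, and so does the force at the origin. Let $\mathfrak s$ be the integral of these self-stresses with respect to $-\bar F'(\theta)\dd\theta\dd\varrho(s)$. The bounds on $\mathfrak s$ follow from $\bar F(0)\le4$.

The difference between $m^{1/4}$ and the triangular truss of Step 1 is free. We have to show that it is nonnegative, that is, that the bars with tension $-1$ are compensated.

\medskip{\it Step 3: Inside the sectors.} Let $z=t_1a_1+t_2a_2$ with $t_1,t_2\in(0,1)$. Put $t=\max\{t_1,t_2\}$ and $\bar r=|ta_1+t_2a_2|=\max\{|z|,\sqrt3t_2\}$. The negative density at $z$ in direction $a_1$ has size
\[
2(1-2t_2)_+\bar F(t)\le8(1-t)(1-2t_2)_+ .
\]
We have $\bar r\le t+\frac34t_2$. For $t_2\le\frac12$ we apply the inequality of arithmetic and geometric means to $1-t$, $\frac38(1-2t_2)$ and three copies of $\frac13(t+\frac34t_2)$. It gives
\[
8(1-t)(1-2t_2)_+\,\bar r^3\le576\,(11/40)^5<0.91 .
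\]
So the negative density is at most $0.91\max\{\bar r,\frac14\}^{-3}$. By Lemma \ref{lem:disc}, the positive density is at least
\[
G(z)+\big(K(\max\{\bar r,\tfrac14\})-K(1)\big)_+\ge\max\{\bar r,\tfrac14\}^{-3}-o(1)
\]
as $T\to\infty$ and $\eps\to0$. This suffices, since $\bar r\le\sqrt3$.

\medskip{\it Step 4: On the six rays.} At distance $t$ from the origin, the tension of $\mathfrak s$ is
\[
\bar F(t)\big(2\varrho([0,t])-1\big)=-\bar F(t)(1-2t)_+^2\ge-4(1-t)(1-2t)_+^2 .
\]
Let $t\le\frac12$ and $R_0=\max\{\frac32t,\frac14\}$. Up to a factor $1-o(1)$, the discs provide at least the tension
\[
\int_{R_0}^1(R-R_0)\,3R^{-4}\dd R=\frac{(1-R_0)^2(1+2R_0)}{2R_0^2}.
\]
For $t\le\frac16$ this equals $\frac{27}4>4$. For $t\ge\frac16$ we have $1-2t\le1-R_0$, so the ratio of the negative to the positive tension is at most
\[
\frac{18t^2(1-t)}{1+3t}\le\frac{9t}{2(1+3t)}\le\frac9{10}.\qedhere
\]
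\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{thm:main}}
\begin{prop}\label{prop:lb}
There is $\eps_0>0$ such that $\calE(v)\ge\calE(v_0)$ for all $\eps\le\eps_0$, all $\alpha\ge5/7$, all $L$ and all slip fields $u$. Equality holds if and only if $u=u_0(\cdot-x_0)$ for some $x_0\in\R^2$.
\end{prop}
\begin{proof}
The energy $\calE(v)$ is nondecreasing in $\alpha$, and it does not depend on $\alpha$ for $u_0$ and its translates. So we may assume $\alpha=5/7$. We fix $T$ such that \eqref{eq:Gprop} and Proposition \ref{prop:truss} hold for all small $\eps$. We write $Q^\eta$ and $M^\eta$ for the form and the symbol of $m^\eta$, and we introduce the three nonnegative quantities
\[
\calR=Q^0(v)-Q^0(v_0),\qquad\calW=\sum_kW|\hat v|^2,\qquad\calC=\sum_{k\neq0}\frac{|k|}{(1+\eps|k|)^2}|\hat v_\perp|^2 .
\]
Both $m^\eta$ and $m^0-m^\eta$ are calibrated. By Lemma \ref{lem:cal}, the excess of each of them over its value at $v_0$ lies between $0$ and $\calR$.

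\medskip{\it Step 1: Comparison of the symbols.} By \eqref{eq:selfstress} and the definition of $G$,
\[
M^0=(f(|k|)-W)\Id-gP_\perp,\qquad g=g_{\mathfrak s}+\int_0^1g_R|K'(R)|\dd R .
\]
Since $W\hat v_0=0$ and $\curl v_0=0$, it follows that
\begin{equation}\label{eq:identity}
\calE(v)-\calE(v_0)=\calR+\calW-\sum_{k\ne0}\Delta(k)|\hat v_\perp|^2,\qquad\Delta(k)=\frac27\,\frac{|k|}{(1+\eps|k|)(1+\frac57\eps|k|)}-g(k).
\end{equation}
We set $\tilde\Delta=\Delta+10^{-3}|k|(1+\eps|k|)^{-2}-\frac23W$ and consider three ranges of frequencies.

By \eqref{eq:Kprop}, \eqref{eq:gR} and Proposition \ref{prop:truss} we have $|g-g_\infty|\le C/(1+k_{\min})$. We apply the first bound of Lemma \ref{lem:gain} for $|k|\le1/\eps$ and the second for $|k|\ge1/\eps$. They give a constant $\kappa_1$ such that $g\ge0.995\,g_\infty$ for $|k|\ge\kappa_1$ and small $\eps$. As $0.995\cdot\frac{\sqrt3}6>\frac27+10^{-3}$, we get $\tilde\Delta\le0$ for $|k|\ge\kappa_1$.

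Next, $|g|\le C|k|^2$ and $\frac23W=(\frac13+o(1))|k|$ as $k\to0$. As $\frac27+10^{-3}<\frac13$, there is $\kappa_0>0$ with $\tilde\Delta\le0$ for $|k|\le\kappa_0$.

Finally we consider the annulus $\kappa_0/2\le|k|\le2\kappa_1$. The vector $k^\perp$ is an eigenvector of $M^\eta(k)$, and we denote its eigenvalue by $M_\perp^\eta$. Since $m^\eta$ is nonnegative and equals $G\I$ outside $B_2$, we have $M^\eta_\perp\ge c$ on the annulus. Moreover, $M^\eta-(f-W)\Id$ is the symbol of a truss in $B_2$ whose second absolute moments are bounded uniformly in $\eps$ and $\eta$. So $M_\perp^\eta$ and each of its derivatives are uniformly bounded on the annulus. There we also have $M^0_\perp-M_\perp^\eta\le C\eta$ and, for small $\eps$,
\[
\tilde\Delta\le M_\perp^0+\tfrac13W-f(\tfrac57|k|)+10^{-3}|k|\le M^0_\perp-\tfrac14|k| .
\]
We can therefore fix $\eta\in(0,\frac14]$ and $\delta\in(0,\frac13)$, independent of $\eps$, such that $\tilde\Delta\le(1-3\delta)M_\perp^\eta$ on the annulus.

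Let $\beta$ be the product of $((1-3\delta)M_\perp^\eta)^{1/2}$ with a fixed smooth radial cut-off, which has values in $[0,1]$, is supported in the annulus, and equals $1$ for $\kappa_0\le|k|\le\kappa_1$. Then $\tilde\Delta\le\beta^2$ everywhere. We define a real function $q$ on $\T$ by $\hat q=i\beta\hat v_\perp$. By \eqref{eq:identity},
\begin{equation}\label{eq:reduced}
\calE(v)-\calE(v_0)\ge\calR+\tfrac13\calW+10^{-3}\calC-\fint q^2 .
\end{equation}

{\it Step 2: Large values of $q$.} For $\Theta\ge1$ let $\psi=q\one_{\{|q|>\Theta\}}$. We define a real vector field $\xi$ by
\[
\hat\xi=-\frac{i\beta\hat\psi}{M_\perp^\eta}\,\frac{k^\perp}{|k|}.
\]
Then the bilinear form of $Q^\eta$ satisfies $Q^\eta(v,\xi)=\fint q\psi=\fint\psi^2$, and $Q^\eta(\xi)\le(1-3\delta)\fint\psi^2$. The multiplier defining $\xi$ is smooth and compactly supported, with uniform bounds. Hence $\fint|\xi|\le C\fint|\psi|\le C\Theta^{-1}\fint\psi^2$.

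Let $\sigma$ be the measure that Lemma \ref{lem:cal} associates to $m^\eta$. Its mass is bounded uniformly in $\eps$, because $\eta>0$ is fixed. By \eqref{eq:probe} and the Cauchy--Schwarz inequality,
\[
\fint\psi^2=\int\fint\ell_N(v)\ell_N(\xi)\dd\sigma\le\int\fint\big(\sqrt{d_N}+1\big)|\ell_N(\xi)|\dd\sigma\le\Big((1-3\delta)\calR\fint\psi^2\Big)^{1/2}+\frac C\Theta\fint\psi^2 .
\]
We fix $\Theta$ so large that this implies
\begin{equation}\label{eq:large}
\fint q^2\one_{\{|q|>\Theta\}}\le(1-2\delta)\calR .
\end{equation}

{\it Step 3: Estimates on a scale $\rho$.} Fix a radial mollifier $\zeta\in C_c^\infty(B_1)$, and let $q_\rho=\zeta_\rho*\curl u$ for $\eps\le\rho\le\rho_0$. Here $\zeta_\rho=\rho^{-2}\zeta(\cdot/\rho)$, and $\rho_0$ is a small constant. As $\hat\zeta$ decays rapidly,
\begin{equation}\label{eq:qrho}
\int_\eps^{\rho_0}\fint q_\rho^2\dd\rho=\sum_{k\ne0}|k|^2|\hat v_\perp|^2\int_\eps^{\rho_0}|\hat\zeta(\rho k)|^2\dd\rho\le C\calC .
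\end{equation}
For $y\in B_\rho(x)$ and $y'\in B_\rho(x\pm4\rho\tau_i)$ we put $N=\pm(n_i(y')-n_i(y))$. With $\langle\cdot\rangle$ denoting the mean over $y$ and $y'$, we define
\[
o_\rho(x)=\sum_{i,\pm}\langle|N|\rangle,\qquad d_\rho(x)=\sum_{i,\pm}\langle N(N-1)\rangle .
\]
The vector $z=\pm(y'-y)$ lies in $B_{2\rho}(4\rho\tau_i)$ and so makes an angle of at most $30^\circ$ with $\tau_i$. Hence $N$ is the value of a probe with $j=0$. By Lemma \ref{lem:disc} and \eqref{eq:Kprop}, the $i$-th component of the free truss $m^0-m^{1/4}$ has density at least $K(z)-K(\frac14)\ge c|z|^{-3}$ at such $z$, if $\rho_0$ is small. The distribution of $z$ has density at most $C\rho^{-2}$, and $2\rho\le|z|\le6\rho$. Fubini's theorem gives
\begin{equation}\label{eq:drho}
\int_\eps^{\rho_0}\fint d_\rho\,\frac{\dd\rho}{\rho^2}\le C\calR .
\end{equation}

Suppose that $o_\rho(x)<\frac12$. Choosing a suitable $y$, we find for each $i$ an integer $j_i$ such that $n_i=j_i$ on at least half of each of the two balls $B_\rho(x\pm4\rho\tau_i)$. For any $y\in B_\rho(x)$, one of the two signs then gives $N=-|n_i(y)-j_i|$ for at least half of the $y'$. Thus the mean of $|n_i-j_i|$ over $B_\rho(x)$ is at most $d_\rho(x)$, and so $|q_\rho(x)|\le Cd_\rho(x)/\rho$. Consequently, at every point,
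\begin{equation}\label{eq:pointwise}
|q_\rho|\le\sqrt{2o_\rho}\,|q_\rho|+Cd_\rho/\rho .
\end{equation}

Fix a weight $\omega\ge c(1+|x|)^{-5}$ with $\int_{\R^2}\omega=1$ whose Fourier transform is supported in $B_1$. Such a weight is obtained by convolving $(1+|x|)^{-5}$ with a nonnegative band-limited Schwartz function. Put $D_\rho=\omega*d_\rho/\rho$. Integers satisfy $|N|\le N(N-1)+N$. Inserting $u=x+v$ in the last term, we find
\begin{equation}\label{eq:length}
\omega*o_\rho/\rho\le D_\rho+16+h_\rho,
\end{equation}
where $h_\rho$ is linear in $v$ and $|\hat h_\rho|\le C|k||\hat v|\one_{\{|k|\le1\}}$. In particular $\fint h_\rho^2\le C\calW$.

\medskip{\it Step 4: Bounded values of $q$.} If $\rho_0$ is small, then $\hat\zeta(\rho k)\ge\frac12$ on the support of $\beta$. So $q$ arises from $q_\rho$ through the multiplier $\beta/(|k|\hat\zeta(\rho k))$, which is smooth with uniform bounds, and therefore $|q|\le C\omega*|q_\rho|$. By \eqref{eq:pointwise}, the Cauchy--Schwarz inequality and \eqref{eq:length},
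\[
q^2\le C\big(D_\rho+1+|h_\rho|\big)\,\rho\,\omega*q_\rho^2+CD_\rho^2 .
\]
Let $\Theta'\ge\Theta^2$. We use the last estimate where $D_\rho\le1$ and $|h_\rho|\le\Theta'$. Elsewhere we use $\Theta^2\le\Theta^2(D_\rho+h_\rho^2/\Theta'^2)$. This gives
\[
\fint\min\{q^2,\Theta^2\}\le\frac{C\Theta^2}{\Theta'^2}\calW+C\Theta'\Big(\rho\fint q_\rho^2+\frac1\rho\fint d_\rho\Big).
\]
We fix $\Theta'$ so large that the first coefficient is at most $\frac16$. Then we average over $\rho\in(\eps,\rho_0)$ with respect to $\dd\rho/\rho$. By \eqref{eq:qrho} and \eqref{eq:drho},
\[
\fint\min\{q^2,\Theta^2\}\le\frac16\calW+\frac C{\log(\rho_0/\eps)}(\calC+\calR).
\]
None of the constants depends on $\eps$, $L$ or $u$. With \eqref{eq:reduced} and \eqref{eq:large} we obtain, for all sufficiently small $\eps$,
\begin{equation}\label{eq:final}
\calE(v)-\calE(v_0)\ge c\,(\calR+\calW+\calC)\ge0 .
\end{equation}

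{\it Step 5: The case of equality.} The translates of $u_0$ all have the same energy. Conversely, let $\calE(v)=\calE(v_0)$. Then $\calR=\calC=0$ by \eqref{eq:final}. By Proposition \ref{prop:truss} and the continuity of $S_i$, the fields $v$ and $v_0$ have the same value of $S_i(z)$ for all $z\notin Z_i$ with $|z|>2$. Taking $z\in\Lambda$ shows that $v$ is $\Lambda$-periodic. Hence $S_i$ is $\Lambda$-periodic, and the two values agree for all $z\notin Z_i$. For $z=t\tau_j$ with $j\ne i$ and $0<t<1$, formula \eqref{eq:probe} now gives $n_i(x+z)-n_i(x)\in\{-1,0\}$. Thus $\partial_{\tau_j}n_i\le0$ in the sense of distributions.

After a translation of $u$ we may assume that $v$ has mean zero. Since $\calC=0$, we have $u=\nabla\Phi$, where $\Phi-|x|^2/2$ is $\Lambda$-periodic. For a direction $e=\sum_ic_i\tau_i$, the relation $\sum_i\tau_i=0$ gives
\[
\partial_e^2\Phi=-\sum_{i<j}(c_i-c_j)^2\,\partial_{\tau_i}\partial_{\tau_j}\Phi\ge0 .
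\]
So $\Phi$ is convex. By periodicity, its Legendre transform satisfies $\Phi^*(\lambda)=\Phi^*(0)+|\lambda|^2/2$ for $\lambda\in\Lambda$. For almost every $x$, the point $u(x)=\nabla\Phi(x)\in\Lambda$ maximizes $\lambda\cdot x-\Phi^*(\lambda)$. It is therefore a point of $\Lambda$ closest to $x$, that is, $u=u_0$.
\end{proof}

\end{document}
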